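\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\Imp{\operatorname{Imp}}
\newcommand\supp{\operatorname{supp}}
\newcommand\mubif{\mu_{\mathrm{bif}}}
\newcommand\cl{\overline}

\begin{document}

\title[The support of the bifurcation measure]{The support of the polynomial bifurcation measure is connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the support $\Sigma_d$ of the bifurcation measure in the space of complex polynomials of degree $d$. This set is the Shilov boundary of the connectedness locus; for $d=2$ it is the boundary of the Mandelbrot set. We prove that $\Sigma_d$ is connected in every degree, and that for $d\geq 3$ no finite set disconnects it. We also prove that $\Sigma_d$ is locally connected at almost every point, and that all higher bifurcation currents have connected support. The proof pushes critical values along external rays, following DeMarco and Pilgrim, and lowers them onto the Julia set in a prescribed order.
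\end{abstract}


\maketitle

\section{Introduction}

Let $\cP_d\simeq\C^{d-1}$ be the space of monic centered polynomials of degree $d\geq 2$. For $f\in\cP_d$, let
$$G_f(z)=\lim_{k\to\infty} d^{-k}\log^+|f^k(z)| \qquad\mbox{and}\qquad L(f)=\sum_{f'(c)=0}G_f(c).$$
The function $L$ is continuous and plurisubharmonic, and its zero set is the {\em connectedness locus} $\cC_d$. The current $T=dd^cL$ is the {\em bifurcation current} \cite{De}. Up to a constant, its top power is the {\em bifurcation measure} $\mubif=T^{d-1}$ \cite{BB,DF}. We write
$$\Sigma_d=\supp\mubif.$$

A polynomial is {\em Misiurewicz} if each critical point eventually falls on a repelling cycle. Dujardin and Favre proved that $\Sigma_d$ is the closure of the set of Misiurewicz polynomials, and also that it is the Shilov boundary of $\cC_d$ \cite{DF}. For these reasons $\Sigma_d$ serves as the higher-degree counterpart of the boundary of the Mandelbrot set, which is $\Sigma_2$.

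\subsection{Connectedness.}
The set $\Sigma_2$ is connected, by the theorem of Douady and Hubbard \cite{DH}. To our knowledge, the connectedness of $\Sigma_d$ has not been decided for any $d\geq 3$. We prove:

\begin{theorem}\label{main}
The support $\Sigma_d$ of the bifurcation measure is connected for every $d\geq 2$. If $d\geq 3$, then $\Sigma_d\setminus F$ is connected for every finite set $F$.
\end{theorem}

The support is therefore connected in the moduli space of polynomials. It is also connected in the space of polynomials with marked critical points; see \S\ref{sec:mainproof}. The second assertion fails for $d=2$, where the parameter $-3/4$ is a cut point.

The locus $\cC_d$ is known to be cell-like \cite{BH,La}, but a property of this kind does not control the Shilov boundary. For example, the set $\{|z|\leq 1,\ |w|\leq 1,\ |zw|\leq 1/2\}$ in $\C^2$ is star-shaped and polynomially convex, and its Shilov boundary consists of two disjoint tori.

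Theorem \ref{main} has the following consequence for the intermediate powers of $T$.

\begin{cor}\label{currents}
The support of $T^k$ is connected for every $1\leq k\leq d-1$.
\end{cor}

\subsection{Local connectivity.}
We call a space {\em locally connected at a point} if the point has arbitrarily small connected neighborhoods, not necessarily open. The proof of Theorem \ref{main} is local in the external angles of the critical values. Combining it with the rigidity theorem of Kozlovski and van Strien \cite{KvS}, we obtain an analog for $\Sigma_d$ of Yoccoz's theorem on the Mandelbrot set \cite{Hu}.

\begin{theorem}\label{lc}
Suppose $f\in\Sigma_d$ has only repelling cycles and is at most finitely renormalizable. Then $\Sigma_d$ is locally connected at $f$. In particular, $\Sigma_d$ is locally connected at $\mubif$-almost every point.
\end{theorem}

\subsection{Sketch of the proof of Theorem \ref{main}.}
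The method comes from the work of DeMarco and Pilgrim on basins of infinity \cite{DP}. They deform a polynomial by prescribing a motion of its critical values along external rays and lifting this motion through a proper map. They connect their spaces of model maps by merging all critical values into one. They then obtain connected sets in parameter space by letting a height $t$ tend to $0$.

Applied directly, this scheme shows that the polynomials with all critical points at height $t$ form a connected set. The limit of these sets as $t\to0$ is a continuum containing $\Sigma_d$, but nothing forces it to lie in $\Sigma_d$. Indeed, there are cubic polynomials outside $\Sigma_3$ at which both critical points are active \cite{IM}.

We therefore lower the critical values in two stages. Let one external angle run over an arc $J$, and hold the other $d-2$ at preperiodic values whose forward orbits miss $J$. First we push the $d-2$ stationary critical values down to the Julia set. The limit is a continuum in an algebraic curve on which only one critical point is free. Then we push down the last critical value. By Montel's theorem on the curve, the new limit lies in $\Sigma_d$. It joins the Misiurewicz polynomials associated to the two ends of $J$. We call such a change of angles a {\em move}.

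The condition on forward orbits is a real restriction, since the obstacles to a move are dense in the space of angles. An argument with forbidden words shows that moves nevertheless connect an arbitrarily fine grid. Finally, merging the critical values links every part of the space of angles to a single polynomial $z^d+v$.

\subsection{Earlier work and other remarks.}
Deformations which push critical values appear earlier in \cite{BDK}. The description of escaping polynomials by critical portraits is due to Goldberg \cite{Go} and Kiwi \cite{Ki}, and we rely on Kiwi's theorems about impressions of portraits. Portraits were used to study $\mubif$ by Dujardin and Favre \cite{DF} and by Gauthier and Vigny \cite{GV}. The new steps here are the construction of continua inside $\Sigma_d$ from moves (Proposition \ref{move}) and the chaining of moves (Proposition \ref{chain}).

Gauthier showed that $\Sigma_d$ has full Hausdorff dimension \cite{Ga1}, and that homeomorphic copies of $(\Sigma_2)^{d-1}$ are dense in it \cite{Ga2}. The latter result supplies many small continua in $\Sigma_d$, but does not join them to each other. As for local connectivity, Lavaurs showed that it fails for $\cC_3$ \cite{La}. Wang has recently obtained both positive and negative results for the bundle of filled Julia sets over the Mandelbrot set, which models a part of $\cC_3$ \cite{Wa}.

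\subsection{Outline.}
Section 2 collects facts about rays and critical values. Section 3 introduces portraits and states the results of Kiwi that we need. In section 4 we push critical values and build a continuum from each move. In section 5 we chain moves together, and in section 6 we prove the three results stated above.

\bigskip
\section{Polynomials and their rays}

In this section we fix notation and prove a path-lifting lemma. Throughout, $n=d-1$, $\T=\R/\Z$, and $\sigma:\T\to\T$ is multiplication by $d$. A general reference is \cite{Mi}.

\subsection{Marked polynomials.}
Let $\cP_d^\times\simeq\C^n$ be the space of polynomials $f\in\cP_d$ together with an ordering $c_1,\ldots,c_n$ of the critical points. Forgetting the order defines a finite branched covering $\rho:\cP_d^\times\to\cP_d$. We set
$$v_j=f(c_j),\qquad h_j(f)=G_f(c_j),\qquad M(f)=\max_j h_j(f).$$
The function $M$ is continuous and proper \cite[Prop.~3.6]{BH}. We refer to $G_f(z)$ as the {\em height} of $z$.

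\subsection{External rays.}\label{rays}
Let $\phi_f$ be the B\"ottcher coordinate tangent to the identity at infinity. It is defined where $G_f(z)>M(f)$, and it is holomorphic in $(f,z)$. For $t>M(f)$, put
$$R_f(\theta,t)=\phi_f^{-1}(e^{t+2\pi i\theta}).$$
We continue this {\em ray of angle $\theta$} downward as a gradient line of $G_f$, parameterized by height. The singular points of $G_f$ are the escaping critical points of $f$ and their iterated preimages. If the ray runs into a singular point $z$, we say it is {\em broken at $z$}, and we define $R_f(\theta,t)$ only for $t>G_f(z)$. Otherwise it is {\em unbroken}.

The set of $(f,\theta,t)$ with $t>0$ for which $R_f(\theta,t)$ is defined is open. On this set $R$ is continuous, and $f(R_f(\theta,t))=R_f(\sigma\theta,dt)$. We will use three further facts.

\begin{itemize}
\item[(R1)] If the ray of angle $\theta$ is broken at $z$, and $f^k(z)=R_f(\theta',t)$, then $\theta'=\sigma^k\theta$.
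\item[(R2)] An unbroken ray of periodic angle lands at a repelling or parabolic periodic point.
\item[(R3)] Suppose the ray of periodic angle $\alpha$ for $f$ is unbroken and lands at a repelling point. Then the same holds for all $g$ near $f$, and $(g,t)\mapsto R_g(\alpha,t)$ extends continuously to $t=0$.
\end{itemize}
Fact (R1) holds because only one gradient line passes through a nonsingular point. For (R2) and (R3), which do not require a connected Julia set, see \cite[Expos\'e VIII]{DH} and \cite[Appendices A and B]{GM}.

\subsection{Lifting paths of critical values.}
The next lemma is a dynamical form of \cite[Lemma 2.1]{DP}. For $N\geq1$, let
\begin{align*}
\Omega_N&=\{f\in\cP_d^\times:\ d^N\min_j h_j(f)>\max_j h_j(f)\},\\
\Delta_N&=\{w\in(\C^*)^n:\ d^N\min_j\log|w_j|>\max_j\log|w_j|\}.
\end{align*}
Define $\Phi_N:\Omega_N\to\Delta_N$ by
$$\Phi_N(f)=\big(\phi_f(f^N(c_1)),\ldots,\phi_f(f^N(c_n))\big).$$

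\begin{lemma}\label{lifting}
Let $f\in\Omega_N$. Every path in $\Delta_N$ starting at $\Phi_N(f)$ lifts to a path in $\Omega_N$ starting at $f$.
\end{lemma}

\proof
The map $\Phi_N$ is holomorphic, and $w=\Phi_N(g)$ satisfies $\log|w_j|=d^Nh_j(g)$. Suppose $\Phi_N(g_k)$ converges in $\Delta_N$. Then $M(g_k)$ is bounded, so a subsequence converges in $\cP^\times_d$. The limit lies in $\Omega_N$, by continuity of the $h_j$. Hence $\Phi_N$ is proper. Its fibers are compact analytic subsets of $\C^n$, so they are finite. Since domain and range have the same dimension, $\Phi_N$ is open. A proper open map with finite fibers lifts paths \cite{Fl}.
\qed

\bigskip
\section{Critical portraits}

Here we describe the space of angles in which moves take place, and its relation to $\Sigma_d$.

\subsection{Chords.}
A {\em chord} is a pair of distinct angles with the same image under $\sigma$. This image is the {\em value} of the chord. We draw a chord as a segment in the closed unit disk. The chords form a finite union of circles, and the value map is a covering from each circle to $\T$.

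Let $\Pi$ be the set of tuples $\Theta=(\Theta_1,\ldots,\Theta_n)$ of pairwise disjoint chords whose values $\theta_1,\ldots,\theta_n$ are distinct. Chords with distinct values cannot share an endpoint. It follows that the value map is a finite covering from $\Pi$ to the space of $n$-tuples of distinct angles. We use the values as local coordinates. Let $\cl\Pi$ be the closure of $\Pi$ in the compact space of all $n$-tuples of chords.

A {\em critical portrait} is a collection of finite sets $A_1,\ldots,A_r\subset\T$ with disjoint convex hulls, such that $|A_i|\geq2$, each $\sigma(A_i)$ is a single angle, and $\sum(|A_i|-1)=n$. Given $\Theta\in\cl\Pi$, regard its chords as the edges of a graph, and let $[\Theta]$ be the collection of vertex sets of the components of this graph.

\begin{lemma}\label{chords}
\begin{enumerate}
\item For each $\Theta\in\cl\Pi$, the collection $[\Theta]$ is a critical portrait, and every critical portrait arises in this way.
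\item For each component $Q$ of $\Pi$ and each $\theta\in\T$, there is $\Theta\in\cl Q$ with $[\Theta]=\{\sigma^{-1}(\theta)\}$.
\item Each $\Theta\in\cl\Pi$ has arbitrarily small open neighborhoods $N$ such that every component of $N\cap\Pi$ has $\Theta$ in its closure.
\end{enumerate}
\end{lemma}

\proof
The chords of an element of $\Pi$ cut the disk into $d$ regions. The total length of the arcs on the boundary of a region is a positive multiple of $1/d$, so it equals $1/d$. No region can lose its arcs in a limit. Hence the chords of $\Theta\in\cl\Pi$ are distinct, do not cross, and form a graph without cycles. So $[\Theta]$ is a critical portrait.

Conversely, given a critical portrait, list each of its sets in cyclic order as $a_1,\ldots,a_k$ and take the chords $\{a_i,a_{i+1}\}$ for $i<k$. Rotating the $i$th chord by $i\delta$, for small $\delta>0$, makes the chords disjoint. A further small perturbation makes their values distinct. This proves (1).

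For (2) we merge the values, as in \cite[Lemma 2.2]{DP}. Take a point of $Q$, represent its values by real numbers in $[\theta,\theta+1)$, and contract them linearly to $\theta$. They remain distinct until the last moment, so the motion lifts to a path in $Q$ converging to some $\Theta\in\cl Q$. The graph of $\Theta$ has $d-1$ edges, no cycles, and vertices among the $d$ points of $\sigma^{-1}(\theta)$. It is therefore a tree on all $d$ points.

For (3), let $N$ be a small cube centered at $\Theta$. Those hyperplanes $\theta_i=\theta_j$ which pass through the center cut $N$ into convex chambers, each with $\Theta$ in its closure. The set $N\cap\Pi$ is a union of some of these chambers.
\qed

\subsection{Visible polynomials.}\label{visible}
Call $f\in\cP_d^\times$ {\em visible} if all critical points escape and there are distinct angles $\theta_1,\ldots,\theta_n$ with
$$v_j=R_f(\theta_j,\,d\,h_j(f))\qquad\mbox{for all } j.$$
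This is a special case of Kiwi's notion of visibility.

The critical points of a visible polynomial are simple, since the $v_j$ are distinct. The part of the ray $\theta_j$ above $v_j$ contains no critical value. So it has exactly two lifts issuing from $c_j$, and these are rays broken at $c_j$. Their angles form a chord $\Theta_j$ with value $\theta_j$. The $n$ pairs of rays have disjoint closures, so the chords are disjoint. We obtain a point $\Theta(f)\in\Pi$, which depends continuously on $f$ by the continuity of rays.

For $Q\subset\Pi$, we define subsets of $\cP_d$ by
$$\cV(Q)=\{\rho(f): f \mbox{ is visible and } \Theta(f)\in Q\},\qquad I(Q)=\cC_d\cap\cl{\cV(Q)}.$$
The set $I(Q)$ is compact.

\subsection{Impressions.}
Kiwi associates to each critical portrait a compact connected subset of $\cC_d$, called its {\em impression}. It consists of the limits in $\cC_d$ of polynomials, visible in his sense, whose portraits tend to the given one. We write $\Imp(\Theta)$ for the impression of $[\Theta]$.

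The topology on portraits is generated by the conditions that a given closed subset of $\T$ lie in a single complementary region of the convex hulls. Convergence in $\cl\Pi$ therefore implies convergence of portraits. We call $\Theta\in\cl\Pi$ {\em preperiodic} if all endpoints of its chords are strictly preperiodic under $\sigma$. This holds whenever all its values are strictly preperiodic.

\begin{theorem}[Goldberg, Bielefeld--Fisher--Hubbard, Kiwi]\label{kiwi}
\mbox{}
\begin{enumerate}
\item For each $\Theta\in\Pi$ and $h>0$, there is a visible $f$ with $\Theta(f)=\Theta$ and $h_j(f)=h$ for all $j$.
\item If $\Theta\in\cl\Pi$ is preperiodic, then $\Imp(\Theta)$ is a single polynomial $f_\Theta$. It is the unique Misiurewicz polynomial for which the rays in each set of $[\Theta]$ land at a common critical point.
\item If one polynomial in $\Imp(\Theta)$ has only repelling cycles, then all of them do, and they all have the same rational lamination.
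\end{enumerate}
\end{theorem}

Here the rational lamination records which rays of rational angle land together. For (1), see \cite{Go}, \cite[\S3]{Ki}, or \cite[\S7]{DF}. Part (2) is \cite[5.3]{Ki}, which builds on \cite{BFH}; it is restated in \cite[\S3.1]{GV}. Part (3) is contained in \cite[Thm.~1]{Ki}.

\begin{lemma}\label{imp}
\begin{enumerate}
\item Let $\Theta\in\cl\Pi$, and let $U$ be an open set containing $\Imp(\Theta)$. Then $I(N\cap\Pi)\subset U$ for all sufficiently small neighborhoods $N$ of $\Theta$.
\item If $\Theta\in\Pi$ is preperiodic, then $I(\{\Theta\})=\{f_\Theta\}$.
\item If preperiodic points $\Theta^k\in\Pi$ converge to $\Theta\in\cl\Pi$, then every limit point of $f_{\Theta^k}$ lies in $\Imp(\Theta)$.
\item If $P$ is a dense set of preperiodic points of $\Pi$, then $\{f_\Theta:\Theta\in P\}$ is dense in $\Sigma_d$.
\end{enumerate}
\end{lemma}

\proof
If (1) failed, a diagonal argument would give visible polynomials converging to a point of $\cC_d\setminus U$, with portraits tending to $[\Theta]$. This contradicts the definition of the impression. The set in (2) is contained in $\Imp(\Theta)$, and it is nonempty by Theorem \ref{kiwi}(1) and the properness of $M$. Part (3) follows from (1) and (2).

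For (4), let $f$ be a Misiurewicz polynomial. Choose a ray landing at each critical value, and pull it back to the corresponding critical points. The angles so obtained are strictly preperiodic and form a critical portrait. By Lemma \ref{chords}(1) and Theorem \ref{kiwi}(2), we have $f=f_\Theta$ for some preperiodic $\Theta\in\cl\Pi$. By (3), $f$ is a limit of polynomials $f_{\Theta^k}$ with $\Theta^k\in P$. Misiurewicz polynomials are dense in $\Sigma_d$, so (4) follows.
\qed

\bigskip
\section{Pushing critical values}

In this section we construct the continua from which $\Sigma_d$ will be assembled.

\subsection{Deforming a visible polynomial.}
The following is a version of the pushing deformation of \cite[Lemma 6.1]{DP}. Condition (\ref{free}) keeps each critical value from being cut off from its ray.

\begin{lemma}\label{push}
Let $(\Theta(u),t(u))$, $u\in[0,1]$, be a path in $\Pi\times(0,\infty)^n$, and let $\theta_j(u)$ be the values of $\Theta(u)$. Assume that for all $u$, all $j,l$, and all $k\geq1$,
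\begin{equation}\label{free}
\sigma^k\theta_j(u)=\theta_l(u)\quad\Longrightarrow\quad d^k\,t_j(u)>t_l(u).
\end{equation}
Let $f_0$ be visible, with $\Theta(f_0)=\Theta(0)$ and $h_j(f_0)=t_j(0)$. Then there is a path of visible polynomials $f_u$, starting at $f_0$, with $\Theta(f_u)=\Theta(u)$ and $h_j(f_u)=t_j(u)$.
\end{lemma}

\proof
Choose $N$ so that $d^N\min_j t_j(u)>\max_j t_j(u)$ for all $u$. By Lemma \ref{lifting}, the path in $\Delta_N$ with coordinates
$$w_j(u)=\exp\big(d^Nt_j(u)+2\pi i\,\sigma^{N-1}\theta_j(u)\big)$$
lifts to a path $f_u$ starting at $f_0$. Then $h_j(f_u)=t_j(u)$. Let $S$ be the set of $u$ such that, for every $j$, the point
$$z_j(u)=R_{f_u}(\theta_j(u),\,d\,t_j(u))$$
is defined and equal to $v_j(f_u)$. We have $0\in S$, and we claim that $S=[0,1]$.

To see that $S$ is open, let $u_0\in S$. For $u$ near $u_0$, the point $z_j(u)$ is defined and moves continuously. Both $z_j(u)$ and $v_j(f_u)$ are sent by $f_u^{N-1}$ to $\phi_{f_u}^{-1}(w_j(u))$. Since $z_j(u_0)$ is nonsingular, $f_{u_0}^{N-1}$ has nonzero derivative there. So $f_u^{N-1}$ is injective on a fixed neighborhood of this point, and $z_j(u)=v_j(f_u)$ for $u$ near $u_0$.

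To see that $S$ is closed, let $u\in\cl S$ and $f=f_u$. If $z_j(u)$ is defined, then it equals $v_j$ by continuity. Suppose some $z_j(u)$ is not defined, and choose such a $j$ with $t_j(u)$ maximal. The ray $\theta_j(u)$ is then broken at a point $z$ with $G_f(z)\geq d\,t_j(u)$. We have $f^{k-1}(z)=c_l$ for some $l$ and some $k\geq1$, and so
$$t_l(u)=d^{k-1}G_f(z)\geq d^k\,t_j(u).$$
By the choice of $j$, the point $z_l(u)$ is defined, and so it equals $v_l=f^k(z)$. Now (R1) gives $\sigma^k\theta_j(u)=\theta_l(u)$, contradicting (\ref{free}).

Thus every $f_u$ is visible. The paths $\Theta(f_u)$ and $\Theta(u)$ have the same values and the same starting point. They coincide because the value map is a covering.
\qed

\subsection{Moves.}
A {\em move} is a path in $\Pi$ with preperiodic endpoints, along which one value $\theta_i$ runs through a closed arc $J$ and the other chords are stationary, and which satisfies
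\begin{equation}\label{avoid}
\sigma^k\theta_j\notin J\cup\{\theta_l: l\neq i\}\qquad\mbox{for all } j\neq i \mbox{ and } k\geq1.
\end{equation}
No condition is placed on the forward orbit of the moving value.

\begin{prop}\label{move}
Let $\gamma$ be a move from $\Theta$ to $\Theta'$. There is a continuum
$$X\subset\Sigma_d\cap I(\gamma)$$
containing $f_\Theta$ and $f_{\Theta'}$. Moreover, let $\alpha$ be a periodic angle in the orbit of a stationary value. Then for every $f\in X$, the ray of angle $\alpha$ lands at a parabolic point or at a point of a critical orbit.
\end{prop}

\proof
We may assume that $i=1$. Choose $\ell,p\geq1$ so that $\alpha_j=\sigma^\ell\theta_j$ is fixed by $\sigma^p$ for every $j\geq2$. Consider the algebraic set
$$Z=\{f\in\cP_d^\times:\ f^{\ell+p}(v_j)=f^\ell(v_j)\mbox{ for all } j\geq2\}.$$
It has dimension at most one. Indeed, $M=h_1$ on $Z$. A component of positive dimension is unbounded, so it meets the open set $\{h_1>0\}$. On $Z\cap\{h_1>0\}$, the holomorphic function $\phi_f(v_1)$ has compact fibers, which must be finite.

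Let $\cU\subset\cP_d^\times$ be the set of polynomials for which the rays $\alpha_2,\ldots,\alpha_n$ are unbroken and land at repelling points. It is open by (R3), and it contains $\rho^{-1}(f_\Theta)$. By Lemma \ref{imp}(2), the compact sets
$$K_h=\rho^{-1}\big(\cl{\cV(\{\Theta\})}\big)\cap\{M\leq h\}$$
decrease to $\rho^{-1}(f_\Theta)$ as $h\to0$. We consider only $h>0$ so small that $K_h\subset\cU$. Define $K_h'$ in the same way from $\Theta'$.

\medskip
{\em Step 1: lowering the stationary values.}
By Theorem \ref{kiwi}(1), there is a visible polynomial with chords $\Theta$ and all critical heights equal to $h$. Let $0<\eps<h$. Using Lemma \ref{push}, first lower $h_2,\ldots,h_n$ to $\eps$ while keeping $h_1=h$, and then follow $\gamma$ with the heights fixed. Condition (\ref{free}) holds for $j=1$ because $h_1$ is the largest height, and for $j\geq2$ because of (\ref{avoid}).

The second part of this deformation is a path in the compact set $\{M=h\}$. Let $X_h$ be a Hausdorff limit of these paths along a sequence $\eps_m\to0$. Then $X_h$ is a continuum which meets $K_h$ and $K_h'$, and $\rho(X_h)\subset\cl{\cV(\gamma)}$. For $f\in X_h$, the only escaping critical point is $c_1$, and $v_1=R_f(s,dh)$ for some $s\in J$. The orbit of $\alpha_j$ misses $J$, so (R1) shows that the rays $\alpha_j$ are unbroken for $f$.

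\medskip
{\em Step 2: the continuum $X_h$ lies in $Z\cap\cU$.}
Suppose $f\in X_h\cap\cU$, and write $f=\lim f_m$ with $f_m$ on the path for $\eps_m$. By (R3),
\begin{equation}\label{lands}
f^\ell(v_j)=\lim_{m\to\infty}R_{f_m}(\alpha_j,d^{\ell+1}\eps_m)=R_f(\alpha_j,0)\qquad(j\geq2).
\end{equation}
This point is fixed by $f^p$, so $f\in Z$.

Conversely, suppose $f\in X_h\cap Z$. Every critical orbit of $f$ is finite or escapes, so $f$ has no parabolic cycle. By (R2), $f\in\cU$.

The set $X_h\cap\cU=X_h\cap Z$ is thus open and closed in $X_h$. It is nonempty because $X_h$ meets $K_h$. Hence it is all of $X_h$, and (\ref{lands}) holds throughout $X_h$.

\medskip
{\em Step 3: lowering the moving value.}
Let $X_0$ be a Hausdorff limit of the continua $X_h$ along a sequence $h\to0$, and put $X=\rho(X_0)$. Then $X$ is a continuum in $I(\gamma)$. It contains $f_\Theta$ and $f_{\Theta'}$, since $X_h$ meets $K_h$ and $K'_h$.

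Let $f\in X_0$. If the ray $\alpha_j$ does not land at a parabolic point of $f$, then (R2), (R3) and (\ref{lands}) show that it lands at $f^\ell(v_j)$. This proves the last assertion of the proposition.

\medskip
{\em Step 4: the continuum $X$ lies in $\Sigma_d$.}
Let $f\in X_0$. By Step 2, $f$ is a limit of points of $Z$ at which $c_1$ escapes, and
\begin{equation}\label{mult}
|(f^p)'(f^\ell(v_j))|\geq1\qquad(j\geq2).
\end{equation}
Choose a local branch $\lambda\mapsto f_\lambda$ of the curve $Z$, with $f_0=f$, on which $c_1$ escapes for a sequence of parameters tending to $0$. The holomorphic functions $\lambda\mapsto f_\lambda^k(c_1)$ are bounded at $0$ and tend to infinity at each parameter of that sequence. So they do not form a normal family near $0$.

Apply Montel's theorem with three repelling periodic points of $f$, continued holomorphically in $\lambda$. We find arbitrarily small $\lambda$ for which $c_1$ falls on a repelling cycle. Such an $f_\lambda$ is postcritically finite, so each of its cycles is repelling or superattracting. By (\ref{mult}), the cycles which absorb $c_2,\ldots,c_n$ have nonzero multipliers when $\lambda$ is small. They are therefore repelling, and $f_\lambda$ is Misiurewicz. Hence $\rho(f)\in\Sigma_d$.
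\qed

\bigskip
\section{Chains of moves}

We now show that there are enough moves to cross any connected open subset of $\Pi$.

\subsection{Angles whose orbits avoid given arcs.}
An {\em $m$-arc} is an arc $[a/d^m,(a+1)/d^m]\subset\T$ with $a\in\Z$. We identify it with the corresponding word of $m$ digits in base $d$. The next lemma uses a weight function of the kind introduced by Erd\H{o}s and Selfridge \cite{ES} and applied to forbidden words by Miller \cite{Ml}.

\begin{lemma}\label{words}
Let $r,K$ be positive integers with $r(2/3)^K\leq1/4$, and let $m>K$. Let $Y\subset\T$, and suppose the set $\cW$ of $m$-arcs meeting $Y$ has at most $r$ elements. Let $D$ be an $m$-arc such that $\sigma^k(D)$ is disjoint from the arcs of $\cW$ for $1\leq k\leq K$. Then $D$ contains a rational angle $\theta$ with $\sigma^k\theta\notin Y$ for all $k\geq1$.
\end{lemma}

\proof
We choose the digits $x_1x_2\cdots$ of $\theta$ one at a time, the first $m$ being those of $D$. Suppose $q\geq m$ digits have been chosen. A {\em threat} is a pair $(k,w)$, with $1\leq k\leq q$ and $w\in\cW$, such that the possibly empty word $x_{k+1}\cdots x_q$ is a prefix of $w$. Give it the weight $(2/3)^{m-(q-k)}$, and let $\Psi_q$ be the total weight of all threats. If $\Psi_q<1$, then in no threat is the prefix all of $w$.

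When $q=m$, the hypothesis on $D$ forces $k>K$ in every threat. So
$$\Psi_m\leq r\sum_{k>K}(2/3)^k=2r(2/3)^K<1.$$
Suppose $\Psi_q<1$. Each threat survives for exactly one choice of the next digit, and its weight is then multiplied by $3/2$. Choose the digit which minimizes the surviving weight, taking the smallest in case of a tie. There are at most $r$ new threats, namely those with $k=q+1$. Therefore
$$\Psi_{q+1}\leq\frac{3}{2d}\,\Psi_q+r(2/3)^m<\frac34+\frac14=1.$$

By induction, no word $x_{k+1}\cdots x_{k+m}$ with $k\geq1$ belongs to $\cW$. So $\sigma^k\theta$ lies in an $m$-arc which misses $Y$. Each new digit is a function of the preceding $m-1$ digits. The sequence is thus eventually periodic, and $\theta$ is rational.
\qed

\subsection{Crossing an open set of portraits.}\label{star}
Fix a finite set $F\subset\cC_d$, with $F$ empty if $d=2$. Let $E$ be the set of periodic angles whose rays land, for some $f\in F$, at a parabolic point or at a point of a critical orbit. The set $E$ is finite and $\sigma$-invariant.

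For an open set $Q\subset\Pi$, let $Q^*$ consist of the points of $Q$ whose values are strictly preperiodic and have orbits disjoint from $E$. This is a dense subset of $Q$. If $\Theta\in Q^*$, then $f_\Theta\in\Sigma_d\cap I(Q)$. Also $f_\Theta\notin F$, because the rays in the orbits of the values land on critical orbits of $f_\Theta$.

\begin{prop}\label{chain}
Let $Q\subset\Pi$ be open and connected. Every continuous function
$$\chi:(\Sigma_d\cap I(Q))\setminus F\to\{0,1\}$$
is constant on $\{f_\Theta:\Theta\in Q^*\}$.
\end{prop}

\proof
Write $\chi(\Theta)=\chi(f_\Theta)$ for $\Theta\in Q^*$. We will use two properties of this function.
\begin{itemize}
\item[(i)] It is locally constant on $Q^*$.
\item[(ii)] It takes the same value at the two ends of any move in $Q$ with endpoints in $Q^*$.
\end{itemize}
Property (i) follows from Lemma \ref{imp}(3). Property (ii) follows from Proposition \ref{move}, provided the continuum $X$ misses $F$. For $d=2$ there is nothing to check. For $d\geq3$ there is a stationary value, and a periodic angle $\alpha$ in its orbit lies outside $E$. The last assertion of Proposition \ref{move} then gives $X\cap F=\emptyset$.

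Call a point of $Q$ {\em good} if it has a neighborhood $N$ such that $\chi$ is constant on $N\cap Q^*$. Since $Q^*$ is dense, $\chi$ is constant on $U\cap Q^*$ for any connected open set $U$ of good points.

Let $r=5n+2|E|$, and choose $K$ with $r(2/3)^K\leq1/4$. Consider the subsets of $Q$ defined by the conditions
$$\sigma^k\theta_j=\theta_l\qquad\mbox{or}\qquad\sigma^k\theta_j\in E,$$
where $1\leq k\leq K$ and $1\leq j,l\leq n$. We call them {\em walls}. In local coordinates, their union is a finite union of hyperplanes.

\medskip
{\em Step 1: a point which lies on no wall is good.}
Let $B\subset Q$ be a small closed cube centered at the point and disjoint from the walls. An {\em $m$-cube} is a product $D=D_1\times\cdots\times D_n$ of $m$-arcs which is contained in $B$. Let $Y(D)$ be the union of $E$, the arcs $D_j$, and the $m$-arcs adjacent to the $D_j$. At most $r$ of the $m$-arcs meet $Y(D)$.

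On $B$, the distance from $\sigma^k\theta_j$ to $E\cup\{\theta_1,\ldots,\theta_n\}$ has a positive lower bound for $1\leq k\leq K$. So for all large $m$, Lemma \ref{words} applies to each side $D_j$ of each $m$-cube $D$, with $Y=Y(D)$. It gives a point $\Theta^D\in D$ with rational values $\theta^D_j$ such that
$$\sigma^k\theta^D_j\notin Y(D)\qquad\mbox{for all } j \mbox{ and all } k\geq1.$$
In particular, each $\theta_j^D$ is strictly preperiodic and its orbit misses $E$.

Suppose $D$ and $D'$ share a face. Pass from $\Theta^D$ to $\Theta^{D'}$ by changing one value at a time, the $j$th within the arc $D_j\cup D'_j$. All these arcs lie in $Y(D)\cap Y(D')$. So each step satisfies (\ref{avoid}) and has its endpoints in $Q^*$. By (ii), $\chi(\Theta^D)=\chi(\Theta^{D'})$. The $m$-cubes form a rectangular array, so $\chi(\Theta^D)$ is the same for all of them.

Now take two points of $Q^*$ in the interior of $B$. For large $m$, each lies in some $m$-cube $D$, and by (i) its value is $\chi(\Theta^D)$. The two values therefore agree.

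\medskip
{\em Step 2: a point near which the walls form a single hyperplane is good.}
The hyperplane cuts a small cube about the point into two halves. By Step 1, $\chi$ is constant on each half. By (i) and (ii), it is enough to find a move from one half to the other with endpoints in $Q^*$.

Let the hyperplane be part of the wall $\sigma^k\theta_i=\theta_l$ or $\sigma^k\theta_i\in E$. We will move $\theta_i$. Fix the other values close to those of the given point. Choose them strictly preperiodic, with eventual periods that are distinct and larger than $K$ and than all periods in $E$. The resulting line meets the hyperplane transversely inside the cube, say at $\theta_i=y$.

We claim that $y\neq\sigma^s\theta_j$ for all $j\neq i$ and $s\geq1$. Suppose first that the wall is $\sigma^k\theta_i=\theta_l$ with $l\neq i$. Equality would give $\theta_l=\sigma^{k+s}\theta_j$. Comparing periods gives $j=l$, so $\theta_l$ would be periodic, contrary to its choice. For the other walls, the eventual period of $y$ is at most $K$ or is a period in $E$, so it differs from that of $\theta_j$. This proves the claim.

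The same comparison of periods shows that no stationary value is a strict forward image of a stationary value. The stationary values have finite orbits, so (\ref{avoid}) holds for every sufficiently short arc $J$ about $y$. Choosing $J$ with strictly preperiodic endpoints whose orbits miss $E$ gives the required move.

\medskip
{\em Step 3.}
The points not covered by Steps 1 and 2 form a closed set which is locally a finite union of affine subspaces of codimension at least two. Its complement in $Q$ is open, dense and connected, and consists of good points. So $\chi$ is constant on the part of $Q^*$ in this complement. By (i), it is constant on $Q^*$.
\qed

\bigskip
\section{Proof that $\Sigma_d$ is connected}

It remains to join the components of $\Pi$ to one another, and then to deduce the other two results.

\subsection{Proof of Theorem \ref{main}.}\label{sec:mainproof}
Let $F\subset\Sigma_d$ be finite, and empty if $d=2$. Define $E$ and $\Pi^*$ as in \S\ref{star}. We must show that any continuous function $\chi:\Sigma_d\setminus F\to\{0,1\}$ is constant.

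Choose a strictly preperiodic angle $\theta$ whose orbit misses $E$. By Theorem \ref{kiwi}(2), the impression of the portrait $\{\sigma^{-1}(\theta)\}$ is a single Misiurewicz polynomial $f_\star$. It has the form $z^d+v$. It is not in $F$, since its ray of angle $\theta$ lands at $v$.

Let $Q$ be a component of $\Pi$. By Proposition \ref{chain}, $\chi$ is constant on $\{f_\Theta:\Theta\in Q^*\}$. By Lemma \ref{chords}(2) and Lemma \ref{imp}(3), this set has $f_\star$ in its closure. Thus $\chi(f_\Theta)=\chi(f_\star)$ for all $\Theta\in\Pi^*$. These polynomials are dense in $\Sigma_d$ by Lemma \ref{imp}(4), so $\chi$ is constant.
\qed

\medskip\noindent{\bf Remark.}
The marked support $\rho^{-1}(\Sigma_d)$ is connected as well. The map $\rho$ is open and closed, so any nonempty open and closed subset of $\rho^{-1}(\Sigma_d)$ maps onto $\Sigma_d$. Such a subset must contain the only point lying over $f_\star$.

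\subsection{Proof of Theorem \ref{lc}.}
We take $F=\emptyset$. Let $f$ be as in the statement, and let
$$P=\{\Theta\in\cl\Pi: f\in\Imp(\Theta)\}.$$
Kozlovski and van Strien prove that $f$ has no invariant line field on its Julia set. They also prove that $f$ is quasiconformally conjugate to any polynomial in $\cC_d$ which has only repelling cycles and the same rational lamination \cite[Thms.~1.1 and 1.2]{KvS}. Such a polynomial is therefore affinely conjugate to $f$, and there are only finitely many of these in $\cP_d$. Impressions are connected, so Theorem \ref{kiwi}(3) gives $\Imp(\Theta)=\{f\}$ for all $\Theta\in P$.

Let $U$ be an open neighborhood of $f$. For each $\Theta\in P$, choose a neighborhood $N_\Theta$ as in Lemma \ref{chords}(3). By Lemma \ref{imp}(1), we may assume that $I(N_\Theta\cap\Pi)\subset U$.

Let $Q$ be a component of $N_\Theta\cap\Pi$. In a compact metric space, distinct components are separated by continuous functions to $\{0,1\}$. Proposition \ref{chain} thus shows that all the polynomials $f_{\Theta'}$ with $\Theta'\in Q^*$ lie in a single component $X_Q$ of $\Sigma_d\cap I(Q)$. Since $\Theta\in\cl Q$ and $X_Q$ is closed, Lemma \ref{imp}(3) gives $f\in X_Q$.

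Let $X$ be the closure of the union of all the sets $X_Q$. It is a connected subset of $\Sigma_d\cap\cl U$. Suppose it is not a neighborhood of $f$ in $\Sigma_d$. By Lemma \ref{imp}(4), there are $\Theta^k\in\Pi^*$ with $f_{\Theta^k}\notin X$ and $f_{\Theta^k}\to f$. Pass to a subsequence converging to some $\Theta\in\cl\Pi$. Then $\Theta\in P$, by Lemma \ref{imp}(3). So $\Theta^k\in N_\Theta$ for large $k$, and hence $f_{\Theta^k}\in X$. This contradiction proves the first assertion.

For $\mubif$-almost every $f$, all cycles are repelling and each critical orbit is dense in the Julia set \cite{DF}. Such an $f$ is not renormalizable, and the second assertion follows.
\qed

\subsection{Proof of Corollary \ref{currents}.}
We may assume that $p=n-k\geq1$. The support of $T^k$ contains the connected set $\Sigma_d$. Suppose the support is disconnected. Then it has a nonempty open and closed subset $A$ disjoint from $\Sigma_d$. The restriction $S$ of $T^k$ to $A$ is a positive closed current. The measure $S\wedge T^p$ is supported in $A\cap\Sigma_d$, so it vanishes.

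Fix $x\in A$ and a number $a>L(x)$. Since $L$ is proper, there is a ball $B\subset\C^n$ containing $x$ with $L>a+1$ near $\partial B$. For small $\eps>0$, the plurisubharmonic function
$$u=\max\{L,\ a+\eps\|z\|^2\}$$
equals $L$ near $\partial B$ and equals $a+\eps\|z\|^2$ near $x$. By Stokes' theorem,
$$\int_B S\wedge(dd^cu)^p=\int_B S\wedge T^p=0.$$
But near $x$, the positive measure on the left is a positive multiple of the trace measure of $S$, whose support contains $x$. This is a contradiction.
\qed

\medskip
The continua of Proposition \ref{move} are limits of paths, and we do not know whether they contain paths. In particular, we have not shown that $\Sigma_d$ is path-connected. The proof also depends on the basin of infinity, so it says nothing about the bifurcation measure on the moduli space of all rational maps.

\bigskip

\end{document}
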